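\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\Id}{\mathrm{Id}}
\numberwithin{equation}{section}

\title{Stability of Einstein--Rosen waves without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cylindrical gravitational waves of Einstein and Rosen, of arbitrary amplitude, are nonlinearly stable solutions of the $3+1$ vacuum Einstein equations. The perturbations are small and decay at a sufficiently high polynomial rate, and no symmetry is imposed on them. Their developments are causally geodesically complete and stay close to the wave. The difficulty is that the wave is not asymptotically flat: its radiation decays like $t^{-1/2}$, and its energy flux produces a term of size one in the metric along the light cone. Following an idea of Huneau, we move the flux into the angular coefficient of the metric by a change of variable. The wave then becomes a decaying perturbation of the Milne metric, in a region slightly larger than the interior of a light cone.
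\end{abstract}

\section{Introduction}

This paper concerns the stability of cylindrical gravitational waves as solutions of the full $3+1$ vacuum Einstein equations. These waves, found by Beck \cite{beck} and by Einstein and Rosen \cite{er}, are the metrics on $\R_t\times\R^3_x$ of the form
\begin{equation}\label{ER}
g_0=e^{2\gamma-2\psi}(-dt^2+dr^2)+e^{-2\psi}r^2d\varphi^2+e^{2\psi}dz^2 .
\end{equation}
Here $(r,\varphi,z)$ are cylindrical coordinates and $\psi(t,r)$ is a smooth radial solution of the flat wave equation on $\R^{1+2}$. With $u=t-r$ and $v=t+r$, the function $\gamma$ is determined by
\begin{equation}\label{gamma}
\partial_v\gamma=(v-u)(\partial_v\psi)^2,\qquad \partial_u\gamma=-(v-u)(\partial_u\psi)^2,\qquad \gamma|_{r=0}=0 .
\end{equation}
The metric $g_0$ is smooth and Ricci flat whatever the size of $\psi$. If $\psi\not\equiv0$ has compactly supported data, then $g_0$ is flat far from the axis, with a deficit angle which can take any value in $(0,2\pi)$.

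The global results available near these solutions assume a symmetry. In cylindrical symmetry, Berger, Chru\'sciel and Moncrief \cite{bcm} obtained global existence and strong cosmic censorship for large data. Andersson, Gudapati and Szeftel \cite{ags} treated large equivariant data with a translation Killing field. Huneau \cite{huneau} kept only the Killing field $\partial_z$ and proved the stability of Minkowski space-time in that class, which contains the small Einstein--Rosen waves. All these works rest on a reduction to $2+1$ dimensions.

Without symmetry, the stability of Minkowski space-time is due to Christodoulou and Klainerman \cite{ck}. Lindblad and Rodnianski \cite{lr} gave a proof in wave coordinates, and more recent work is described in \cite{shen,low}. Luk and Oh \cite{lo} proved the stability of large dispersive solutions. These theorems are about asymptotically flat space-times, and $g_0$ does not decay at all in the $z$ direction. For nonlinear wave equations on a fixed space-time, solutions of infinite extent have been studied under localized perturbations, for instance plane waves in \cite{aw,az}.

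We show that Einstein--Rosen waves are stable under localized perturbations which break all their symmetries. To our knowledge this was open even for waves of small amplitude.

\subsection{Asymptotic behaviour of the waves}

We extend $\psi$ to an even function of $r\in\R$, and write $\jp{u}=\sqrt{1+|u|^2}$. Our only assumption on the wave is
\begin{equation}\label{D}
|\partial_u^i\partial_v^j\psi|\leq C_{ij}\jp{u}^{-\frac12-i}\jp{v}^{-\frac12-j}\quad\text{on }\R^2,\text{ for all }i,j\geq0 .
\end{equation}
The constants $C_{ij}$ may be large. Every radial solution with smooth compactly supported data satisfies \eqref{D}. Indeed the case $i=j=0$ is the classical decay estimate (see \cite[Chapter 6]{hor}), and it also applies to the derivatives of $\psi$ along translations, boosts and scaling. On the plane $x^2=0$ these fields give $\partial_u,\partial_v,u\partial_u$ and $v\partial_v$. The Weber--Wheeler--Bonnor pulses \cite{ww}, given by $\psi=c\,\mathrm{Re}\,[(1+iu)^{-1/2}(1+iv)^{-1/2}]$ up to scaling, satisfy \eqref{D} as well.

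Ashtekar, Bi\v c\'ak and Schmidt \cite{abs1,abs2} analysed these space-times at null infinity. Three features matter for us.
\begin{itemize}
\item In the null directions orthogonal to the axis, the curvature decays only like $t^{-1/2}$.
\item In the other directions $\psi\sim t^{-1}$ in general, and light rays drift logarithmically, at a rate which depends on the direction.
\item As $v\to\infty$, the function $\gamma$ has a limit $\gamma_\infty(u)$, which measures the energy not yet radiated at retarded time $u$. Hence $g_0$ does not approach the Minkowski metric along the light cone.
\end{itemize}

\subsection{The initial data}

Let $(\bar g_0,k_0)$ be the metric and second fundamental form induced by $g_0$ on $\{t=0\}$. We consider smooth solutions $(\bar g,k)$ of the vacuum constraint equations on $\R^3$ such that
\begin{equation}\label{small}
\sum_{|I|\leq 8}\left(|\partial^I(\bar g-\bar g_0)|+|\partial^I(k-k_0)|\right)\leq\ep\jp{x}^{-M},
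\end{equation}
in Cartesian coordinates, with $M$ large. When $\psi=0$, the positive mass theorem forces such data to be slices of Minkowski space-time. For a non trivial wave there is no such rigidity, and the perturbation can be prescribed freely on any bounded set.

\begin{prp}\label{prpdata}
Assume that $\psi\not\equiv0$ has compactly supported data. Let $B\subset\R^3$ be a closed ball, and let $(\bar g_n,k_n)$ be vacuum data on a fixed neighbourhood of $B$ which converge smoothly to $(\bar g_0,k_0)$. For large $n$, their restrictions to $B$ extend to smooth vacuum data on $\R^3$ which equal $(\bar g_0,k_0)$ outside a fixed compact set and converge to $(\bar g_0,k_0)$ in $C^8$. For a suitable choice of $B$ and $(\bar g_n,k_n)$, the developments have no non zero Killing field.
\end{prp}

This is an application of the gluing theorems of \cite{cs,cd}. It is proved in Appendix \ref{appdata} and is not used in the proof of stability.

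\subsection{Notations and classical tools}

We set $\q M_+=[0,\infty)\times\R^3$, $a_\pm=\max(\pm a,0)$, and $m=\mathrm{diag}(-1,1,1,1)$. The constants in $\lesssim$ and $\approx$ may depend on $\psi$. A constant which does not is called absolute.

\paragraph{Even functions}
Let $F$ be a smooth even function of $r$ on a bounded interval, possibly depending on parameters. Then $F$ and $(F-F|_{r=0})/r^2$ are smooth functions of $(x^1,x^2)$, and each of their $C^k$ norms is bounded by some $C^{k'}$ norm of $F$ (see \cite{whitney}). If $F$ and $G$ are even and agree at $r=0$, the same is therefore true of the components of
\begin{equation}\label{even}
Fdr^2+Gr^2d\varphi^2=F\left((dx^1)^2+(dx^2)^2\right)+\frac{G-F}{r^2}(x^1dx^2-x^2dx^1)^2 .
\end{equation}

\paragraph{The local Cauchy problem}
Smooth vacuum data have a maximal globally hyperbolic development. Every globally hyperbolic vacuum development of an open subset of the data embeds isometrically in it \cite{cbg}. We also use local existence, energy estimates and uniqueness in domains of dependence for quasilinear wave systems \cite{cb,hor}. Finally, consider a smooth solution of a quasilinear symmetric hyperbolic system on a bounded time interval, with support in a fixed compact set. If it is bounded in $C^1$ and the system stays uniformly hyperbolic, then it is bounded in every $H^k$ \cite[Chapter 2]{majda}.

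\subsection{Main Result}

If $n$ is a unit time-like vector field for $g_0$, we denote by $|\cdot|_n$ the norm on tensors given by the Riemannian metric $g_0+2n^\flat\otimes n^\flat$.

\begin{thm}\label{main}
Let $g_0$ be an Einstein--Rosen wave satisfying \eqref{D}. There exist $M,C,\delta,\ep_0>0$ and a unit time-like vector field $n$ on $(\q M_+,g_0)$ with the following property. Let $(\bar g,k)$ be smooth vacuum data on $\R^3$ satisfying \eqref{small} with $\ep\leq\ep_0$. Then their maximal globally hyperbolic development is future and past causally geodesically complete. Moreover, the causal future of the initial slice can be identified with $\q M_+$ in such a way that its metric $g$ satisfies
\begin{equation}\label{concl}
|g-g_0|_n\leq C\ep,\qquad
|\Riem(g)-\Riem(g_0)|_n\leq\frac{C\ep}{\left[(1+t+|x|)(1+(t-|x|)_+)\right]^{1+\delta}} .
\end{equation}
\end{thm}

Combined with Proposition \ref{prpdata}, this gives the following space-times.

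\begin{cor}
Every angle in $(0,2\pi)$ is the deficit angle of a globally hyperbolic, causally geodesically complete vacuum space-time without Killing fields, whose data are those of an Einstein--Rosen wave outside a compact set.
\end{cor}

\paragraph{Comments on Theorem \ref{main}}
\begin{itemize}
\item The wave is not assumed to be small, and the perturbation has no symmetry.
\item The exponent $M$ depends on the wave and is large. Perturbations with a tail in $1/|x|$ are not covered. Neither are perturbations independent of $z$, so that Theorem \ref{main} complements \cite{huneau} and does not contain it.
\item At late times inside the light cone, $n$ is close to the velocity of the inertial observers issued from the origin. Our gauge follows these observers. The perturbation changes their final velocities by $O(\ep)$, which is why \eqref{concl} gives decay for the curvature only. The rate is not optimal.
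\item The argument in the interior owes much to earlier work. The use of hyperboloids goes back to Friedrich \cite{fr86}, and the damping of the Bianchi equations by the Milne expansion to Andersson and Moncrief \cite{am}; see \cite{wy} for non compact slices. Coupling the Bianchi equations to transport equations for a frame is one of the reductions of Friedrich \cite{fr96}. Near the light cone, our vector fields resemble those of Hintz and Vasy \cite{hv}. The main new point is Proposition \ref{prpback}, which brings the wave within reach of these methods.
\end{itemize}

\subsection{Sketch of the proof}

In \cite{huneau}, the energy flux of a $2+1$ dimensional wave creates a metric coefficient without decay. Huneau's key observation is that this is an effect of the coordinates. In a gauge built from the flux, the flux only appears in the angular coefficient of the metric, multiplied by $(r-t)/r$. She then solves the equations around an approximate solution, in a gauge adapted to it. We use both ideas, in the following steps.
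\begin{itemize}
\item We replace $u$ by $U$, where $dU=e^{2\gamma_\infty(u)}du$. The flux is then confined to a term of size $(1+u_-)/r$ in the angular coefficient. However large the wave is, this term tends to zero in the region $|x|-t\lesssim t^\kappa$, where $\kappa>0$ is small.
\item We foliate this region by slightly bent hyperboloids. In frames adapted to them, $g_0$ differs from the flat metric by $O(t^{-\kappa})$. The slow radiation is harmless because the frames are boosted along its direction of propagation. The logarithmic drift is harmless because it is much smaller than $t^\kappa$.
\item Outside this region a rough estimate is enough. Perturbations of $g_0$ grow at most polynomially, and a point at time $t$ only sees the data at distance $t^{\kappa/4}$ or more. For large $M$ this yields an approximate solution $\wt g$ on $\q M_+$ which is exact in the exterior.
\item We correct $\wt g$ in the interior. The curvature satisfies a damped symmetric hyperbolic system, and the frame and connection are recovered by integration.
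\end{itemize}

\section{The background metric}

\subsection{A change of variable}

On $\{t\geq0,r\geq0\}=\{v\geq|u|\}$, we write $F\in S^{a,b}$ if $|\partial_u^i\partial_v^jF|\lesssim\jp{u}^{a-i}\jp{v}^{b-j}$ for all $i,j$. Since $v-u\in S^{0,1}$, equations \eqref{gamma} and \eqref{D} give $\partial_v\gamma\in S^{-1,-2}$ and $\partial_u\gamma\in S^{-3,0}$. Hence $\gamma_\infty(u)=\lim_{v\to\infty}\gamma(u,v)$ exists, and
$$\gamma-\gamma_\infty(u)\in S^{-1,-1},\qquad \gamma_\infty'\leq0,\qquad|\gamma_\infty^{(i)}(u)|\lesssim\jp{u}^{-2-i}\quad(i\geq1).$$
Evaluating the first relation on the axis gives $|\gamma_\infty(u)|\lesssim\jp{u}^{-2}$ for $u\geq0$. So $\gamma_\infty$ is bounded and non negative, and
\begin{equation}\label{symb}
\psi\in S^{-\frac12,-\frac12},\qquad\gamma\in S^{0,0},\qquad\mu:=\gamma-\gamma_\infty(u)-\gamma_\infty(v)\in S^{-1,-1}.
\end{equation}
By \eqref{even}, the Cartesian components of $g_0$ and $g_0^{-1}$ are bounded on $\q M_+$, with all their derivatives. We define
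$$\Phi(u)=u-\int_u^\infty\left(e^{2\gamma_\infty(u')}-1\right)du',\qquad U=\Phi(u),\qquad V=\Phi(v),$$
$$T=\frac{V+U}{2},\qquad\rho=\frac{V-U}2,\qquad X=(X^0,\vec X)=(T,\rho\cos\varphi,\rho\sin\varphi,z).$$
We have $1\leq\Phi'\lesssim1$ and $\Phi(u)\leq u$. The functions $\Phi$ and $\Phi^{-1}$ are symbols of order $1$, and $\Phi(u)-u$ is a symbol of order $-1$ on $u\geq0$. The functions $T$ and
\begin{equation}\label{ratio}
\frac\rho r=\int_0^1\Phi'(u+\lambda(v-u))d\lambda
\end{equation}
are even in $r$. So $(t,x)\mapsto X$ is a diffeomorphism of $\R^4$, and all derivatives of positive order of this map and of its inverse are bounded. From now on $m$ also denotes the Minkowski metric of the coordinates $X$. Since $e^{2\gamma}du\,dv=e^{2\mu}dU\,dV$, we obtain
\begin{equation}\label{newform}
g_0=e^{2\mu-2\psi}\,m+e^{-2\psi}\left(\frac{r^2}{\rho^2}-e^{2\mu}\right)\rho^2d\varphi^2+\left(e^{2\psi}-e^{2\mu-2\psi}\right)dz^2 .
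\end{equation}
The coefficient of $\rho^2d\varphi^2$ vanishes on the axis. The flux now enters only through $r/\rho$ and through the decaying function $\mu$.

\subsection{Causal curves}

There are $c_0>0$ and $C_1>1$ such that, if $|g-g_0|\leq c_0$ in the coordinates $(t,x)$, then $dt$ is time-like for $g$ and causal curves satisfy $|dx/dt|<C_1$. We set
$$\Lambda=C_1t+\sqrt{4+|x|^2},\qquad q=|\vec X|-T .$$
The function $\Lambda$ increases along future directed causal curves of any such metric. The properties of $\Phi$ give, on $\q M_+$,
\begin{equation}\label{elem}
\begin{gathered}
T\leq t,\qquad r\leq\rho,\qquad u\geq U\geq-q,\qquad|t-T|+|\rho-r|\lesssim1+u_-,\\
\Lambda\leq(C_1+1)T+C(1+q_+),\qquad q|_{t=0}\lesssim\jp{x}.
\end{gathered}
\end{equation}

\begin{lm}\label{lmcausal}
Let $c_0$ be small enough. Consider a future directed causal curve from $p_1$ to $p_2$ in $\q M_+$, for a metric $g$ which satisfies $|g-g_0|\leq c_0(1+t)^{-2}$ along it. Then
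$$q(p_2)\leq q(p_1)+C\log\Lambda(p_2),$$
where $C$ depends only on $\psi$.
\end{lm}

\begin{proof}
We parametrize the curve by $t$ and write $\epsilon=c_0(1+t)^{-2}$. All the functions below are Lipschitz along it. By \eqref{ER}, $\dot r^2\leq1+C\epsilon$, so $\dot u,\dot v\geq-C\epsilon$. As $\dot u+\dot v=2$, this implies $\frac12\leq\dot T\lesssim1$. By \eqref{newform},
$$\dot\rho^2+e^{4\psi-2\mu}\dot z^2\leq\dot T^2+C\epsilon .$$
In particular $\dot z^2\lesssim|\dot U\dot V|+\epsilon\lesssim|\dot u|+\epsilon$. Since $|e^{4\psi-2\mu}-1|\lesssim\jp{u}^{-1}$, we get
$$\dot q\leq\sqrt{\dot\rho^2+\dot z^2}-\dot T\lesssim\jp{u}^{-1}|\dot u|+\epsilon .$$
We conclude by integrating, using $|\dot u|\leq\dot u+C\epsilon$ and $|u|\leq\Lambda(p_2)$.
\end{proof}

\subsection{A foliation by bent hyperboloids}

Let $\Hy=\{y\in\R^{1+3}:m(y,y)=-1,\ y^0>0\}$ be hyperbolic space, with metric $g_\Hy$ and connection $\nabla$. The half-space model provides a global orthonormal frame $Z_1,Z_2,Z_3$ with constant connection coefficients. On $\R_s\times\Hy$ we add $Z_0=\partial_s$. We write $\nu^a$ for the dual coframe and $Z^I$ for a product of $|I|$ of these fields. The indices $a,b,c,d$ run from $0$ to $3$, and $i,j$ from $1$ to $3$.

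The vectors $E_0=y$ and $E_i=Z_iy$ form an orthonormal basis of $\R^{1+3}$. We have $dE_b=\omega_*{}^a{}_bE_a$, where the forms $\omega_*{}^a{}_b$ have constant coefficients in the coframe $\nu$, and
\begin{equation}\label{omegastar}
\omega_*(Z_0)=0,\qquad\omega_*{}^i{}_0=\omega_*{}^0{}_i=\nu^i .
\end{equation}
They are the connection forms of the flat Milne metric $e^{2s}(-ds^2+g_\Hy)$ in the coframe $e^s\nu^a$. A linear form $\ell$ on $\R^{1+3}$ satisfies $\sum_i\ell(E_i)^2=\ell(y)^2+m^{-1}(\ell,\ell)$. Therefore, with absolute constants,
\begin{equation}\label{linear}
|Z^I\ell(E_a)|^2\leq C_I\left(2\ell(y)^2+m^{-1}(\ell,\ell)\right).
\end{equation}

Let $0<\kappa\leq\frac1{14}$. For $s>0$ we set $P=e^sy$ and $f=(P^0)^\kappa$, and we identify $(s,y)$ with the point of space-time whose coordinates are
\begin{equation}\label{bend}
X=(P^0-f,P^1,P^2,P^3).
\end{equation}
This is a diffeomorphism onto its image. With $\zeta=e^{-2s}(P^0)^{1+\kappa}=e^{-s}y^0f$ and $s_0$ large, we define
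$$\q D=\{s\geq s_0,\ \zeta<3\},\qquad\q C=\{s\geq s_0+1,\ \zeta\leq2\}.$$
The function $\zeta$ decreases with $s$ at fixed $y$. The slices $\Sigma_s$ of $\q D$ are balls of $\Hy$, of volume $O(e^{2s})$. On $\q D$ we have $T\approx P^0$ and $q<f$. So $\q D\subset\q M_+$, and \eqref{elem} gives
\begin{equation}\label{sizes}
e^s\lesssim T\approx\Lambda\approx\jp{v},\quad f\approx T^\kappa,\quad u\geq-f,\quad e^{2s}\gtrsim T^{1+\kappa},\quad(y^0)^2\lesssim T^{1-\kappa}.
\end{equation}
We regard $E_a$ as the vector field on $\q D$ with components $E_a^\lambda$ in the coordinates $X$. By \eqref{linear},
\begin{equation}\label{crude}
|Z^IE^\lambda_a|\lesssim y^0,\qquad|Z^IX|\lesssim T .
\end{equation}

Let $\theta_\flat^a$ be the coframe dual to $E_a$. It is orthonormal for $m$, and its connection forms are exactly $\omega_*$. Differentiating \eqref{bend} gives $\theta_\flat^a=e^s\nu^a+m^{ab}E_b^0\,df$. Since $\log f=\kappa(s+\log y^0)$, we have $|Z^If|\leq C_I\kappa f$ for $|I|\geq1$. As $\zeta<3$, there is an absolute constant $C_*$ such that the matrix $(\Theta_\flat)^a_b=e^{-s}\theta_\flat^a(Z_b)$ satisfies
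\begin{equation}\label{flatframe}
|Z^I(\Theta_\flat-\Id)|\leq C_*\kappa\quad\text{on }\q D,\text{ for }|I|\leq6 .
\end{equation}

\subsection{Estimate of the wave in the hyperboloidal frame}

\begin{prp}\label{prpback}
On $\q D$ we have, with a constant independent of $s_0$,
$$\left|Z^I\left(g_0(E_a,E_b)-m_{ab}\right)\right|\lesssim T^{-\kappa}\quad\text{for }|I|\leq6 .$$
\end{prp}

\begin{proof}
\emph{The region $\rho\leq T/2$.} Here $u\approx v\approx T$. By \eqref{symb} and \eqref{ratio}, the functions $\psi$, $\mu$ and $r/\rho-1$ are symbols of order $-1$ in $(T,\rho)$, and they are even in $\rho$. We rescale by $T$ and apply \eqref{even} to \eqref{newform}. This gives $|\partial_X^I(g_0-m)|\lesssim T^{-1-|I|}$ for the components in the coordinates $X$. By \eqref{crude} and \eqref{sizes}, the quantity to be estimated is $O((y^0)^2T^{-1})=O(T^{-\kappa})$.

\emph{The region $\rho\geq T/2$.} We fix a point and rotate the coordinates so that $\varphi=0$ there. All the inequalities below are evaluated at this point, after differentiation. Let
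$$\wt U=P^0-\rho=U+f,\qquad K=1+\frac f{\jp{u}}.$$
Then $\wt U\lesssim K\jp{u}$, and $e^{2s}+z^2=\wt U(P^0+\rho)\approx\wt UT$. We apply \eqref{linear} to the null form $P^0-P^1$, whose value is $\wt U$, to the form $P^2$, whose value is $0$, and to $P^3$. We obtain
\begin{gather*}
|Z^I(P^0-P^1)|\lesssim\wt U,\qquad|Z^IE_a^2|\lesssim1,\qquad|Z^IP^2|\lesssim e^s,\\
|Z^IE_a^3|^2\lesssim e^{-2s}(e^{2s}+z^2)\lesssim T^{-\kappa}K\jp{u}.
\end{gather*}
Since $\rho\,d\varphi(E_a)=(P^1E_a^2-P^2E_a^1)/\rho$ and $e^sy^0\approx\rho$, it follows that
\begin{equation}\label{forms}
|Z^I(\rho\,d\varphi(E_a))|\lesssim1,\qquad|Z^I(dz(E_a)dz(E_b))|\lesssim T^{-\kappa}K\jp{u}.
\end{equation}
Next, the identity $\wt U=P^0-P^1-(P^2)^2/(\rho+P^1)$ gives $|Z^I\wt U|\lesssim\wt U+e^{2s}/T\lesssim\wt U$. Hence $|Z^IU|\lesssim K\jp{u}$, and also $|Z^IV|\lesssim T$. As $\Phi^{-1}$ is a symbol of order $1$, the chain rule yields
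\begin{equation}\label{chain}
|Z^IF|\lesssim K^{|I|}\jp{u}^aT^b\quad\text{for }F\in S^{a,b}.
\end{equation}

We now estimate the terms of \eqref{newform}, using $K\lesssim T^\kappa$ and $7\kappa\leq\frac12$. By \eqref{chain},
$$|Z^I\psi|+|Z^I\mu|\lesssim K^6\jp{u}^{-\frac12}T^{-\frac12}\lesssim T^{-\kappa}.$$
The function $2(\rho-r)=(\Phi(v)-v)-(\Phi(u)-u)$ and its derivatives along $\jp{u}\partial_u$ and $\jp{v}\partial_v$ are $O(1+u_-)=O(f)$. So $|Z^I(r/\rho-1)|\lesssim K^6fT^{-1}\lesssim T^{-1/2}$. With \eqref{forms}, this settles the first two terms. The contribution of the last term is bounded by a constant times
$$K^7\jp{u}^{\frac12}T^{-\frac12-\kappa}\lesssim\left(\jp{u}^{\frac12}+f^7\right)T^{-\frac12-\kappa}\lesssim T^{-\kappa}.$$
This proves Proposition \ref{prpback}.
\end{proof}

\section{Bootstrap assumptions and proof of Theorem \ref{main}}

The constants are chosen in the following order. First comes a small absolute constant $\eta$, fixed in Lemma \ref{lmenergy} and in Section \ref{secproof}. We then set $\kappa=\min(\frac1{14},\frac\eta{2C_*})$. Next we choose $M$, then $s_0$, then a large number $L$, and finally $\ep_0$.

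\subsection{The approximate solution}

\begin{prp}\label{prpext}
There exists $M$ such that the following holds if $L$ is large enough and $\ep$ is small enough depending on $L$. There is a smooth metric $\wt g$ on $\q M_+$ which induces the data $(\bar g,k)$ and satisfies
\begin{equation}\label{close}
|\partial^I(\wt g-g_0)|\leq C_L\ep\Lambda^{-10}\quad\text{for }|I|\leq6 .
\end{equation}
Moreover, the closure $\q J$ of the $\wt g$-causal future of the support of $\Ric(\wt g)$ is contained in
$$\q F=\{\Lambda\geq L,\ q\leq2\Lambda^{\kappa/2}\}.$$
\end{prp}

Proposition \ref{prpext} is proved in Section \ref{secext}. Being the closure of a causal future, $\q J$ contains its own $\wt g$-causal future. For $L$ large we have
\begin{equation}\label{incl}
\q J\subset\q F\subset\q C .
\end{equation}
Indeed, $T\approx\Lambda$ on $\q F$ by \eqref{elem}. If we define $P$ by \eqref{bend}, then $P^0-|\vec P|=f-q\geq f/2$. So $P$ is time-like and $e^{2s}\geq fP^0/2$, which gives $\zeta\leq2$ and $s\geq s_0+1$.

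To a coframe $\theta^a$ on $\q D$ we associate the metric $m_{ab}\theta^a\theta^b$, the dual frame $e_a$ and the connection forms $\omega^a{}_b$. If $W$ is the Weyl tensor, we set
$$\Theta^a_b=e^{-s}\theta^a(Z_b),\qquad\omega_b=\omega(Z_b)\in\mathfrak{so}(1,3),\qquad\q W_{abcd}=e^{2s}W(e_a,e_b,e_c,e_d).$$

\begin{lm}\label{lmframe}
For $s_0$ large and $\ep$ small, $\wt g$ has an orthonormal coframe $\wt\theta$ on $\q D$ such that, for $|I|\leq4$,
\begin{align}
|Z^I(\wt\Theta-\Id)|+|Z^I(\wt\omega_b-\omega_{*b})|&\leq\eta,\label{b1}\\
|Z^I\wt\omega_0|+|Z^I\wt{\q W}|&\lesssim e^{-\kappa s},\label{b2}\\
|Z^I(e^{2s}\Ric(\wt g)(\wt e_a,\wt e_b))|&\lesssim C_L\ep e^{-4s}.\label{b3}
\end{align}
\end{lm}

\begin{proof}
We assume $C_L\ep\leq1$. By \eqref{close} and \eqref{crude}, Proposition \ref{prpback} also holds for $\wt g$. The Gram--Schmidt process applied to $(E_a)$ then gives a coframe with $|Z^I(\wt\Theta-\Theta_\flat)|\lesssim e^{-\kappa s}$ for $|I|\leq6$.

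The brackets of the $Z_a$ have constant coefficients, and connection forms are unchanged by a constant rescaling of the coframe. So $\omega_b$ is a fixed smooth function of $(\Theta,Z\Theta)$, and $\q W$ is a fixed smooth function of $(\Theta,Z\Theta,Z^2\Theta)$. For $\Theta_\flat$ their values are $\omega_{*b}$ and $0$. Hence $Z^I(\wt\omega_b-\omega_{*b})$ and $Z^I\wt{\q W}$ are $O(e^{-\kappa s})$. This proves \eqref{b2}. With \eqref{flatframe} it also proves \eqref{b1} for large $s_0$.

Since $\Ric(g_0)=0$, the Cartesian derivatives of $\Ric(\wt g)$ of order at most $4$ are $O(C_L\ep T^{-10})$. Each $Z_a$ costs a factor $T$, and $e^{2s}(y^0)^2\lesssim T^2$. This gives \eqref{b3}.
\end{proof}

Except in Section \ref{secext}, the constants may from now on depend on $s_0$ and $L$.

\subsection{The gauge and the bootstrap assumptions}

\begin{df}
A solution on $[s_0,S)$ is a smooth coframe $\theta$ on $\q D\cap\{s<S\}$ whose metric is Ricci flat, which equals $\wt\theta$ outside $\q J$, and which satisfies
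\begin{equation}\label{gauge}
\theta(\partial_s)=\wt\theta(\partial_s),\qquad\omega(\partial_s)=\wt\omega(\partial_s).
\end{equation}
\end{df}

Our unknowns are the differences
$$\alpha=\Theta-\wt\Theta,\qquad\beta_b=\omega_b-\wt\omega_b,\qquad w=\q W-\wt{\q W}.$$
By \eqref{gauge}, $\alpha^a_0=0$ and $\beta_0=0$. By \eqref{incl}, the unknowns have compact support in each slice, and we extend them by zero to $\Hy$. We write $\|\cdot\|$ for the norm of $H^3(\Hy)$. Since the connection coefficients are constant, it may be computed with $Z_1,Z_2,Z_3$ or with $\nabla$. The space $H^3(\Hy)$ is an algebra and embeds in $C^1$. The bootstrap assumption is
\begin{equation}\label{boot}
\|\alpha(s)\|+\|\beta(s)\|\leq\eta\quad\text{for }s_0\leq s<S .
\end{equation}

\begin{prp}\label{prpimp}
There is a constant $C$, independent of $S$ and $\ep$, such that every solution satisfying \eqref{boot} obeys
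$$\|\alpha(s)\|+\|\beta(s)\|\leq C\ep,\qquad\|w(s)\|\leq C\ep e^{-\kappa s}.$$
\end{prp}

Proposition \ref{prpimp} is proved in Sections \ref{secstr} and \ref{secen}.

\begin{prp}\label{prpcont}
A solution on $[s_0,S)$ which satisfies \eqref{boot}, with $S<\infty$, extends to a solution on a larger interval.
\end{prp}

Proposition \ref{prpcont} is proved in Section \ref{seccont}.

\subsection{Proof of Theorem \ref{main}}\label{secproof}

\paragraph{Global existence}
By \eqref{incl}, $\wt\theta$ is a solution on $[s_0,s_0+1)$. Among its extensions which satisfy \eqref{boot}, we take a maximal one. If $C\ep\leq\eta/2$, Propositions \ref{prpimp} and \ref{prpcont} show that it is defined on all of $\q D$. We extend its metric by $\wt g$ outside $\q J$. This gives a smooth vacuum metric $g$ on $\q M_+$ with data $(\bar g,k)$.

On $\q D$ we have $\Theta=\Id+O(\eta)$ and $\omega_b=\omega_{*b}+O(\eta)$, with absolute constants. So $\partial_s$ and $ds$ are time-like, and causal curves satisfy $|dy/ds|_{g_\Hy}\leq2$. The time orientations given by $\partial_s$ on $\q D$ and by $\partial_t$ outside $\q J$ agree, because $\partial_sT>0$.

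\paragraph{The initial slice is a Cauchy hypersurface}
Consider a past inextendible causal curve. It cannot stay in $\q J$, because $s$ decreases along it and $\q C\cap\{s\leq S\}$ is compact for every $S$. Once it has reached a point $p\notin\q J$, it cannot return to $\q J$. Otherwise it would be $\wt g$-causal until its first return, and $p$ would lie in the $\wt g$-causal future of $\q J$. It is therefore $\wt g$-causal from $p$ on, and it reaches $\{t=0\}$.

\paragraph{Geodesic completeness}
Let $c$ be a future inextendible causal geodesic. If it meets $\q J$, it stays there, by the previous paragraph. If it does not, it is $\wt g$-causal and $\Lambda\to\infty$ along it, so by Lemma \ref{lmcausal} it eventually stays in $\q F$. In both cases $c$ eventually stays in $\q C$, and $s\to\infty$ along it.

Let $p^a=\theta^a(\dot c)$, for an affine parameter. We have $\nu^a(\dot c)=e^{-s}(p^a+O(\eta)p^0)$. By \eqref{omegastar}, the geodesic equation gives
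$$\dot p^0=-\omega^0{}_i(\dot c)p^i=-e^{-s}\Big(\sum_i(p^i)^2+O(\eta)(p^0)^2\Big),\qquad\dot s=(1+O(\eta))e^{-s}p^0 .$$
For small $\eta$ it follows that $e^{-s}p^0$ decreases. So $\dot s$ is bounded, and the affine parameter tends to infinity.

The space-time $(\q M_+,g)$ embeds in the maximal development. Every inextendible causal geodesic of the latter crosses the initial slice, and from there on it is a complete geodesic of $(\q M_+,g)$. So the maximal development is future complete, and $\q M_+$ is the whole causal future of the slice. Assumption \eqref{D} is invariant under $t\mapsto-t$, so the same argument gives past completeness, after increasing $M$ and decreasing $\ep_0$ if necessary.

\paragraph{The estimates \eqref{concl}}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $\q C$ and supported in the interior of $\q D$. Let $n$ be the $g_0$-unit vector in the direction of $\chi E_0+(1-\chi)\partial_t$. An orthonormal frame containing $n$ has Cartesian components of size $O(\Lambda^{1/2})$. So \eqref{close} gives, on $\q M_+$,
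$$|\wt g-g_0|_n+|\Riem(\wt g)-\Riem(g_0)|_n+|\Ric(\wt g)|_n\lesssim\ep\Lambda^{-8}.$$
It remains to compare $g$ with $\wt g$ on $\q C$. There $|\cdot|_n$ is equivalent to the size of the components in the frame $\wt e_a$. By Proposition \ref{prpimp} and \eqref{b2},
$$|g-\wt g|_n\lesssim\ep,\qquad|\Riem(g)-W(\wt g)|_n\lesssim e^{-2s}\left(|w|+|\alpha||\wt{\q W}|\right)\lesssim\ep e^{-(2+\kappa)s}.$$
We have $e^{2s}\gtrsim\Lambda$ by \eqref{sizes}. When $t\geq|x|$, \eqref{elem} also gives $e^{2s}\geq P^0(f-q)\geq P^0(t-|x|-C)$. Hence $e^{2s}\gtrsim\Lambda(1+(t-|x|)_+)$, and \eqref{concl} holds with $\delta=\kappa/2$. \qed

\section{The exterior region}\label{secext}

In this section we prove Proposition \ref{prpext}. We use the wave map gauge with respect to $g_0$ (see \cite{cb}). With $\Upsilon_a=g_{ab}g^{cd}(\Gamma(g)-\Gamma(g_0))^b_{cd}$, the reduced equations
\begin{equation}\label{reduced}
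\Ric(g)_{ab}-\tfrac12\left(\nabla^g_a\Upsilon_b+\nabla^g_b\Upsilon_a\right)=0
\end{equation}
form a quasilinear wave system for $h=g-g_0$, of which $h=0$ is a solution. They are tensorial, and they are unchanged when $g$ and $g_0$ are multiplied by the same constant. If $\Upsilon=0$ and the constraints hold on an open subset of $\{t=0\}$, then $g$ is Ricci flat in its domain of dependence.

\subsection{Polynomial growth of perturbations}

\begin{lm}\label{lmpoly}
There exist $A,c>0$ with the following property. Let $R\geq2$ and $\epsilon R^A\leq c$. Consider smooth Cauchy data for \eqref{reduced}, not necessarily satisfying the constraints, with
$$\sum_{|I|\leq8}|\partial_x^Ih|+\sum_{|I|\leq7}|\partial_x^I\partial_th|\leq\epsilon\jp{x}^{-A}.$$
Then \eqref{reduced} has a smooth solution on $\{\Lambda\leq R\}$, and $|\partial^Ih|\lesssim\epsilon R^A$ there for $|I|\leq6$.
\end{lm}

\begin{proof}
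We define $\tau,\xi\geq0$ by $u=\sinh(\tau-\xi)$ and $v=\sinh(\tau+\xi)$. Then $t=\sinh\tau\cosh\xi$ and $r=\cosh\tau\sinh\xi$. With $\Omega^2=\jp{u}\jp{v}=\cosh^2\tau+\sinh^2\xi$, we have
$$g_0=e^{2\gamma-2\psi}\Omega^2(-d\tau^2+d\xi^2)+e^{-2\psi}r^2d\varphi^2+e^{2\psi}dz^2 .$$
The fields $\partial_\tau$ and $\partial_\xi$ are $\jp{v}\partial_v\pm\jp{u}\partial_u$. By \eqref{symb}, $\psi$ and $\gamma$ are bounded with all their derivatives in $(\tau,\xi)$. The derivatives of positive order of $\log\Omega$ are bounded, and so are those of $\log r$ for $\xi\geq1$.

To each $p\in\q M_+$ we attach the coordinates
$$\Big(\tau,\ \xi,\ \frac{r(p)}{\Omega(p)}\varphi,\ \frac z{\Omega(p)}\Big)\ \text{ if }\xi(p)\geq2,\qquad\Big(\tau,\ \xi\cos\varphi,\ \xi\sin\varphi,\ \frac z{\Omega(p)}\Big)\ \text{ if }\xi(p)<2 .$$
We use them on the product of $[\tau(p),\tau(p)+1]$ with the spatial unit ball centred at $p$. In the first case $r/\Omega\geq\tanh\xi$, so this is indeed a chart. In these charts, $\Omega(p)^{-2}g_0$ and its inverse are bounded with all their derivatives, uniformly in $p$; near the axis we use \eqref{even}. The field $\partial_\tau$ is uniformly time-like and is normal to the level sets of $\tau$. For overlapping charts, the derivatives of the transition maps and the ratios of the factors $\Omega(p)$ are uniformly bounded. Finally, the map from the chart at $p$ to the coordinates $(t,x)$ has derivatives of size $O(\Lambda(p))$ and Jacobian comparable to $\Omega(p)^4\geq1$. So each derivative of its inverse is bounded by a power of $\Lambda(p)$.

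Let $\q E(\tau)$ be the supremum, over the points $p$ at time $\tau$, of the $H^8\times H^7$ norm of $\Omega(p)^{-2}(h,\partial_\tau h)$ on the unit ball of the chart at $p$. In the charts, \eqref{reduced} is a quasilinear wave system for $\Omega(p)^{-2}h$ with uniformly smooth coefficients, and it admits the zero solution. We apply the local theory on a truncated cone in each chart, and patch the solutions by uniqueness. This gives $c_1,\tau_1,C_2>0$ such that, if $\q E(\tau)\leq c_1$, the solution extends smoothly to $[\tau,\tau+\tau_1]$, with $\q E\leq C_2\q E(\tau)$ on that interval. By iteration there is $A_1$ such that the solution exists and satisfies
$$\q E(\tau)\leq C_2e^{A_1\tau}\q E(0)$$
as long as the right-hand side is at most $c_1$.

If $A$ is large, then $\q E(0)\lesssim\epsilon$. On $\{\Lambda\leq R\}$ we have $e^\tau\leq1+2t\leq3R$. By the Sobolev embedding and the equation, $\q E$ controls all derivatives of order at most $6$ in the charts. Returning to $(t,x)$ costs a fixed power of $R$. The lemma follows for $A$ large enough.
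\end{proof}

\subsection{Proof of Proposition \ref{prpext}}

We turn $(\bar g,k)$ into Cauchy data for \eqref{reduced} in the usual way: the lapse and shift are those of $g_0$, and their time derivatives are determined by $\Upsilon=0$. By \eqref{small}, the sum appearing in Lemma \ref{lmpoly} is $O(\ep\jp{x}^{-M})$. We set
$$M=A+\frac{4(A+10)}\kappa,\qquad L_j=2^jL,\qquad\lambda_j=L_j^{\kappa/4}.$$
Let $h_0$ be the solution of \eqref{reduced} with these data. For $j\geq1$, let $h_j$ be the solution whose data are multiplied by a cut-off function equal to $0$ for $|x|\leq\lambda_j/2$ and to $1$ for $|x|\geq\lambda_j$. Lemma \ref{lmpoly} applies to $h_j$ with $R=4L_j$ and $\epsilon\lesssim\ep\lambda_j^{A-M}=\ep L_j^{-A-10}$. It applies to $h_0$ with $R=4L$ and $\epsilon\lesssim\ep$. So for small $\ep$ and all $j\geq0$,
$$|\partial^Ih_j|\leq C_L\ep L_j^{-10}\quad\text{on }\{\Lambda\leq4L_j\},\text{ for }|I|\leq6 .$$
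In particular, Lemma \ref{lmcausal} applies to $g_0+h_j$ on this set.

Let $(\chi_j)_{j\geq0}$ be a partition of unity on $\R$ with uniformly bounded derivatives, where $\chi_0$ is supported in $(-\infty,L_1)$ and $\chi_j$ in $(L_{j-1},L_{j+1})$. We define
$$\wt g=g_0+\sum_{j\geq0}\chi_j(\Lambda)h_j .$$
Estimate \eqref{close} holds. For large $L$, the data of $h_j$ are not truncated on the support of $\chi_j(\Lambda)$. So $\wt g$ induces $(\bar g,k)$.

On $\{\Lambda<L\}$ we have $\wt g=g_0+h_0$, which is Ricci flat. Now let $p$ satisfy $L_j\leq\Lambda(p)\leq L_{j+1}$ and $q(p)>\Lambda(p)^{\kappa/2}$. Near $p$, only $h_j$ and $h_{j+1}$ contribute to $\wt g$. The causal past of a point near $p$, for the metric $g_0+h_j$, lies in $\{\Lambda<4L_j\}$. By Lemma \ref{lmcausal} and \eqref{elem}, it meets $\{t=0\}$ only at points where
$$C\jp{x}\geq q(0,x)\geq L_j^{\kappa/2}-C\log L_j .$$
For large $L$ this implies $|x|>\lambda_{j+1}$, where neither set of data is truncated. So near $p$ we have $h_j=h_{j+1}$, and $\wt g=g_0+h_j$ is Ricci flat.

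Thus $\Ric(\wt g)$ is supported in $\{\Lambda\geq L,\ q\leq\Lambda^{\kappa/2}\}$. By Lemma \ref{lmcausal} applied to $\wt g$, on the causal future of this set we have $\Lambda\geq L$ and $q\leq\Lambda^{\kappa/2}+C\log\Lambda\leq2\Lambda^{\kappa/2}$. Since $\q F$ is closed, $\q J\subset\q F$. \qed

\section{Structure of the equations}\label{secstr}

Let $\theta$ be a solution satisfying \eqref{boot}.

\paragraph{The frame and the connection}
We evaluate Cartan's equations
$$d\theta^a=-\omega^a{}_b\wedge\theta^b,\qquad d\omega^a{}_b+\omega^a{}_c\wedge\omega^c{}_b=\tfrac12R^a{}_{bcd}\,\theta^c\wedge\theta^d$$
on the commuting fields $Z_0,Z_i$, and subtract the same equations for $\wt\theta$. By \eqref{gauge}, the terms containing a derivative along $Z_i$ cancel. There remain
\begin{align}
\partial_s\alpha^a_i+\alpha^a_i&=(\beta_i)^a{}_b\wt\Theta^b_0-(\wt\omega_0)^a{}_b\alpha^b_i,\label{eqa}\\
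\left(\partial_s\beta_i+[\wt\omega_0,\beta_i]\right)^a{}_b&=\wt\Theta^c_0\left(w^a{}_{bcd}\Theta^d_i+\wt{\q W}^a{}_{bcd}\alpha^d_i\right)+(\q R_{1})^a{}_{bi}.\label{eqb}
\end{align}
The term $\q R_1$ comes from the Ricci part of the curvature of $\wt g$. It is linear in $e^{2s}\Ric(\wt g)(\wt e_a,\wt e_b)$, with coefficients quadratic in $\wt\Theta$.

\paragraph{The curvature}
We identify a tensor $W$ having the symmetries of a Weyl tensor with the pair of symmetric trace-free matrices $\mathsf E_{ij}=W_{0i0j}$ and $\mathsf H_{ij}={}^*W_{0i0j}$, that is, with a vector of $\R^{10}$. Let $\pi$ be the representation of $\mathfrak{so}(1,3)$ on this space, and let $D$ be the space-time connection. The parts symmetric in $i,j$ of $-D^aW_{ai0j}$ and $-D^a\,{}^*W_{ai0j}$ are
$$D_0\mathsf E-J^kD_k\mathsf H,\qquad D_0\mathsf H+J^kD_k\mathsf E .$$
Here $D_a\mathsf E$ and $D_a\mathsf H$ stand for the components of $D_aW$, and $(J^k\mathsf H)_{ij}$ is the symmetric part of $\pm\epsilon_{kil}\mathsf H_{lj}$, the sign depending on the orientation (see \cite{fr96}). The operators $J^k$ are antisymmetric. So these two expressions form $A^aD_aW$, where $A^0=\Id$ and the $A^k$ are constant symmetric matrices.

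For the Weyl tensor of a metric, the Bianchi identities express $A^aD_aW$ linearly in terms of $D\Ric$. Since $e_a=e^{-s}(\Theta^{-1})^b_aZ_b$, we have $e^{3s}A^aD_aW=\q L\q W$, where
$$\q L=B^b(\Theta)\left(Z_b+\pi(\omega_b)-2\delta^0_b\right),\qquad B^b(\Theta)=(\Theta^{-1})^b_aA^a .$$
The matrices $B^b$ are symmetric. We have $\q L\q W=0$ and $\wt{\q L}\,\wt{\q W}=\q R_2$, where $\q R_2$ is linear in the frame components of $e^{3s}\wt D\Ric(\wt g)$. Subtracting gives $\q Lw=F$, with
\begin{equation}\label{eqw}
F=-\left(B^b(\Theta)-B^b(\wt\Theta)\right)\left(Z_b+\pi(\wt\omega_b)-2\delta^0_b\right)\wt{\q W}-B^b(\Theta)\pi(\beta_b)\wt{\q W}-\q R_2 .
\end{equation}
The terms $\q R_1$ and $\q R_2$ are supported in $\q J$. Since the slices have volume $O(e^{2s})$, \eqref{b1} and \eqref{b3} give
\begin{equation}\label{source}
\|\q R_1\|+\|\q R_2\|\lesssim\ep e^{-3s}.
\end{equation}

\paragraph{The damping}
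We regard $w$ as a pair of symmetric trace-free tensors on $\Hy$. For $\Theta=\Id$ and $\omega=\omega_*$, the operator $\q L$ is
\begin{equation}\label{model}
\q L_*=\partial_s+A^i\nabla_i+1 .
\end{equation}
To see this, consider the tensor $W$ of type $(1,3)$ with components $e^{-2s}w$ in the Milne frame $e^{-s}Z_a$. Its components in the frame $Z_a$ are $w$. By the conformal covariance of the divergence of Weyl tensors in dimension four, its divergence for the Milne metric is $e^{-s}$ times the divergence of $e^sW$ for the product metric $-ds^2+g_\Hy$. Hence $\q L_*w=e^{-s}(\partial_s+A^i\nabla_i)(e^sw)$, which is \eqref{model}. The tensor $A^iZ_i$ is parallel on $\Hy$, because it is built from the metric and the volume form.

\section{Energy estimates}\label{secen}

\subsection{Estimate of the curvature}

\begin{lm}\label{lmenergy}
If the absolute constant $\eta$ is small enough, then
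$$\|w(s)\|\lesssim\int_{s_0}^se^{-(s-s')/2}\|F(s')\|ds' .$$
\end{lm}

\begin{proof}
All the constants in this proof are absolute. By \eqref{b1}, \eqref{boot} and \eqref{eqa}, the matrices $B^b-A^b$ and their first derivatives are $O(\eta)$ pointwise. By \eqref{model}, the equation $\q Lw=F$ can be written
$$\partial_sw+(A^i+Q^i)\nabla_iw+w=Qw+(B^0)^{-1}F,\qquad B^0(A^i+Q^i)=B^i .$$
Here $Q^i$ and $Q$ are smooth functions of $(\Theta,\omega_b)$ which vanish at $(\Id,\omega_{*b})$. Each of them is the sum of its value on the approximate solution, which is $O(\eta)$ in $C^3(\Sigma_s)$, and of a term which is $O(\eta)$ in $H^3$.

Let $w_k=\nabla^kw$ for $k\leq3$. We differentiate the equation $k$ times and multiply by $B^0$. This gives
$$B^0\partial_sw_k+B^i\nabla_iw_k+B^0w_k=F_k,\qquad\|F_k\|_{L^2}\leq C\sum_{l<k}\|w_l\|_{L^2}+C\eta\|w\|+C\|F\| .$$
The sum comes from the curvature of $\Hy$, when $\nabla^k$ is commuted with $\nabla_i$. The term $C\eta\|w\|$ bounds $\nabla^k(Qw)$ and the products $\nabla^lQ^i\,\nabla^{k+1-l}w$ with $1\leq l\leq k$, thanks to the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$.

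Let $\q E_k=\int_\Hy\langle B^0w_k,w_k\rangle$. The $B^b$ are symmetric and $w$ has compact support, so an integration by parts gives
$$\q E_k'+2\q E_k\leq C\eta\,\q E_k+C\|F_k\|_{L^2}\q E_k^{1/2}.$$
For $0<\sigma<1$ we set $\q E=\sum_{k\leq3}\sigma^{2k}\q E_k$. When $l<k$ we have $\sigma^{2k}\q E_l^{1/2}\q E_k^{1/2}\leq\sigma\q E$. Therefore
$$\q E'+2\q E\leq C(\sigma+\sigma^{-3}\eta)\q E+C\|F\|\q E^{1/2}.$$
We choose $\sigma$ and then $\eta$ so that $C(\sigma+\sigma^{-3}\eta)\leq1$. Then $\q E'+\q E\leq C\|F\|\q E^{1/2}$. Since $\q E\approx\|w\|^2$ and $\q E(s_0)=0$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prpimp}}

Let $N=\|\alpha\|+\|\beta\|$. We insert \eqref{b1}, \eqref{b2}, \eqref{boot} and \eqref{source} in \eqref{eqw}, \eqref{eqb} and \eqref{eqa}. This gives
\begin{align}
\|F\|&\lesssim e^{-\kappa s}N+\ep e^{-3s},\label{e1}\\
\|\partial_s\beta\|&\lesssim\|w\|+e^{-\kappa s}N+\ep e^{-3s},\label{e2}\\
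\|\partial_s\alpha+\alpha\|&\lesssim\|\beta\|+e^{-\kappa s}N .\label{e3}
\end{align}
The curvature of the wave always multiplies an unknown, so only pointwise bounds on it are needed. We set
$$G(s)=\ep+\int_{s_0}^se^{-\kappa s'}N(s')ds' .$$
All the unknowns vanish at $s=s_0$. Lemma \ref{lmenergy} and \eqref{e1} give $\int_{s_0}^s\|w\|\lesssim\int_{s_0}^s\|F\|\lesssim G(s)$. Then \eqref{e2} gives $\|\beta(s)\|\lesssim G(s)$. Since $G$ is non decreasing, \eqref{e3} gives
$$\|\alpha(s)\|\lesssim\int_{s_0}^se^{-(s-s')}\left(\|\beta\|+e^{-\kappa s'}N\right)ds'\lesssim G(s).$$
Hence $G'\lesssim e^{-\kappa s}G$. By Gronwall's lemma, $N\lesssim G\lesssim\ep$. Finally \eqref{e1} becomes $\|F\|\lesssim\ep e^{-\kappa s}$. As $\kappa<\frac12$, Lemma \ref{lmenergy} yields $\|w\|\lesssim\ep e^{-\kappa s}$. \qed

\section{Continuation of the solution}\label{seccont}

We prove Proposition \ref{prpcont}. Equations \eqref{eqa}, \eqref{eqb} and $\q Lw=F$ form a quasilinear symmetric hyperbolic system for $(\alpha,\beta,w)$, with smooth coefficients. The solution is supported in the compact set $\q C\cap\{s\leq S\}$, and it is bounded in $C^1$ by Proposition \ref{prpimp}. So it is bounded in every $H^k$, and $\theta$ extends smoothly up to $s=S$.

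The slice $\Sigma_S$ is space-like and carries smooth vacuum data. We attach to $\q D\cap\{s\leq S\}$ the future part of their maximal development. The result is a smooth vacuum space-time $\q N$, because in Gaussian coordinates the data determine the Taylor series of the metric on both sides of $\Sigma_S$.

Let $\q B=\{y:\zeta(S,y)<\frac52\}$. For $y\in\q B$ we define a curve $c_y(s)$ in $\q N$, and an orthonormal frame along it, by the ordinary differential equations
\begin{equation}\label{ode}
\dot c_y=\wt\theta^a(\partial_s)\,e_a,\qquad D_{\dot c_y}e_b=\wt\omega^a{}_b(\partial_s)\,e_a .
\end{equation}
The coefficients are evaluated at $(s,y)$. The initial values at $s=S$ are the point $(S,y)$ and the frame already constructed there. For $s$ close to $S$, the map $(s,y)\mapsto c_y(s)$ is a diffeomorphism onto its image. By \eqref{gauge}, it is the identity for $s\leq S$. Pulling back the coframe dual to $(e_a)$, we extend $\theta$ smoothly to $[S,S')\times\q B$ for some $S'>S$. The extension is Ricci flat, and \eqref{ode} says that it satisfies \eqref{gauge}.

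It remains to check that $\theta=\wt\theta$ outside $\q J$. If $S'-S$ is small, then $[S,S')\times\q B$ lies in the future domain of dependence of $\Sigma_S$ for $\wt g$. Let $\q O$ be the complement of $\q J$ in this domain. Since $\q J$ contains its causal future, $(\q O,\wt g)$ is a future development of $\Sigma_S\setminus\q J$. It is Ricci flat and has the same data as $g$, so it embeds isometrically in $\q N$. The lines of constant $y$ are time-like, so those which end in $\q O$ stay in $\q O$ back to $\Sigma_S$. Their images, with the images of the frame $\wt e_a$, solve \eqref{ode}. By uniqueness, $\theta=\wt\theta$ on $\q O\cap([S,S')\times\q B)$.

Finally, for $S'-S$ small, the part of $\q J$ with $S\leq s\leq S'$ projects to a compact subset of $\q B$. We may therefore extend $\theta$ by $\wt\theta$ to all of $\q D\cap\{s<S'\}$. \qed

\appendix

\section{Construction of initial data}\label{appdata}

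A KID of a vacuum data set is an element of the kernel of the adjoint of the linearized constraint operator. KIDs are the restrictions to the slice of the Killing fields of the development \cite{moncrief}. We use the following form of the gluing theorem of Corvino--Schoen \cite{cs} and Chru\'sciel--Delay \cite[Section 5]{cd}.

\begin{thm}\label{glue}
Let $\q U$ be a bounded connected open set with smooth boundary, and let $d_0$ be smooth vacuum data near $\overline{\q U}$. Let $\iota$ be an involution which preserves $\q U$ and $d_0$, and leaves no non zero KID of $d_0$ on $\q U$ invariant. Let $d_n$ be $\iota$-invariant data which converge smoothly to $d_0$ and satisfy the constraints outside a fixed compact subset of $\q U$. Then, for large $n$, one can make $d_n$ satisfy the constraints by adding a smooth correction supported in $\overline{\q U}$, which tends to zero in $C^8$.
\end{thm}

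In these references the constraints are solved up to a finite dimensional error, parametrized by the KIDs of $d_0$. With $\iota$-invariant weights the construction commutes with $\iota$. The error is then invariant, hence zero.

\begin{proof}[Proof of Proposition \ref{prpdata}]
Assume that the data of $\psi$ are supported in $\{r<R\}$. After a translation, $B\subset\{z>2\}$. The map $\iota(x^1,x^2,z)=(x^1,-x^2,-z)$ preserves $g_0$ and reverses $\partial_z$ and $\partial_\varphi$. Let $\q U$ be a large ball centred at the origin, with $B$ and $\iota B$ removed. It contains the cylinder $\q U'=\{r\leq R+1,\ |z|\leq1\}$.

We claim that every Killing field $\mathsf K$ of $g_0$ near $\{0\}\times\q U$ is a combination of $\partial_z$ and $\partial_\varphi$. Killing fields are determined by their germ at a point, so we may work near $\q U'$. For $r\geq R$ and small $t$,
$$g_0=e^{2\gamma_0}(-dt^2+dr^2)+r^2d\varphi^2+dz^2,$$
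with a constant $\gamma_0>0$. This metric is flat, and its holonomy around the axis is a non trivial rotation. Its Killing fields are therefore spanned by $\partial_z$, $\partial_\varphi$, $\partial_t$ and the boost in the $(t,z)$ plane. Suppose that the claim fails. We replace $\mathsf K$ by $[\partial_z,\mathsf K]$ if it has a boost component. After normalizing and subtracting multiples of $\partial_z$ and $\partial_\varphi$, we may assume that $\mathsf K=\partial_t$ for $r\geq R$.

Then $\mathsf K$ commutes with $\partial_z$ and $\partial_\varphi$ everywhere. It preserves their lengths, so $\mathsf K\psi=\mathsf Kr=0$. The $(t,r)$ component of Killing's equation gives $\partial_r\mathsf K^t=0$, so $\mathsf K^t=1$. Thus $\partial_t\psi=0$ near $t=0$, and $\psi(0,\cdot)$ is harmonic with compact support. This contradicts $\psi\not\equiv0$ and proves the claim.

We now interpolate between $(\bar g_n,k_n)$ and $(\bar g_0,k_0)$ with a fixed cut-off function equal to $1$ near $B$. We make the symmetric modification near $\iota B$. Theorem \ref{glue} then gives the first part of the proposition.

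For the second part, we choose Euclidean coordinates $x'$ centred at a point $x_0$ of the flat region $r>R$, and a small ball $B$ in their domain which does not contain $x_0$. Near $B$ we take the Schwarzschild data
$$\bar g_n=\Big(1+\frac1{n|x'|}\Big)^4|dx'|^2,\qquad k_n=0 .$$
Suppose that infinitely many of the developments have a non zero Killing field. We normalize its $1$-jet at a point of $B$. This jet is propagated along curves by a linear differential equation whose coefficients converge. So a subsequence converges to a non zero KID of $(\bar g_0,k_0)$, which is $c_1\partial_z+c_2\partial_\varphi$ by the claim. Killing fields of the Schwarzschild metric preserve the area radius. So on $B$ the limit is a Euclidean Killing field tangent to the spheres centred at $x_0$, and it must vanish at $x_0$. This forces $c_1=c_2=0$, a contradiction.
\end{proof}

\end{document}
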